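\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}
\numberwithin{equation}{section}

\def\F{{\mathbb F}}
\def\K{{\mathbb K}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\Qbar{\overline{\Q}}
\def\cC{{\mathcal C}}
\def\cO{{\mathcal O}}
\def\cY{{\mathcal Y}}
\def\eps{\varepsilon}
\def\mand{\qquad\mbox{and}\qquad}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Counting $S_n$-Fields Uniformly in the Degree]{On Counting Number Fields with Symmetric Galois Group Uniformly in the Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

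\begin{abstract}
In this paper, we count number fields of degree $n$ with Galois group $S_n$ and absolute discriminant at most $X$ when $n$ is allowed to grow with $X$. We prove that there are at least $X^{1/2-\eps}$ of them as soon as $X\ge c(\eps)^n$. Apart from the value of the constant, this range is best possible. In particular, for $c^n\le X\le n^{(1-\delta)n}$ such fields outnumber the main term in Bhargava's conjecture by a factor which is superexponential in $n$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $\K$ be a number field of degree $n$ and discriminant $D_\K$. We call $\K$ an {\it $S_n$-field\/} if its normal closure over $\Q$ has Galois group $S_n$, and we denote by $N_n(X)$ the number of isomorphism classes of $S_n$-fields with $|D_\K|\le X$.

For fixed $n$, Bhargava~\cite{Bh} has conjectured that $N_n(X)\sim b_nX$ as $X\to\infty$. His constant $b_n$ is the proportion of elements of order at most $2$ in $S_n$, multiplied by a factor which lies between two positive absolute constants. Thus,
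\begin{equation}\label{eq:bn}
b_n=n^{-n/2}e^{O(n)}.
\end{equation}
As for lower bounds, Ellenberg and Venkatesh~\cite{EV} have shown that $N_n(X)\gg_n X^{1/2+1/n^2}$. Bhargava, Shankar and Wang~\cite{BSW1} have improved this to
\begin{equation}\label{eq:BSW}
N_n(X)\gg_n X^{1/2+1/n},
\end{equation}
and in~\cite{BSW2} to the exponent $1/2+1/(n-1)$ for $n\ge3$. All these estimates require $X$ to be large in terms of $n$.

The question of how large $X$ has to be is closely related to that of minimal discriminants. By Minkowski's bound, $N_n(X)=0$ unless $X$ is at least exponential in $n$. Class field towers~\cite{GS,HM} contain fields whose discriminants are only exponential, but these fields have many subfields. Odlyzko~\cite[Section~2]{Odl} asks what happens in prime degree, where there are none. The polynomial $x^n-x-1$ defines an $S_n$-field~\cite{Osada}, and its discriminant is of order $n^n$. Taken literally,~\eqref{eq:bn} suggests that the first $S_n$-field should not appear much before $X=n^{n/2}$.

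\subsection{Our point of view}

A polynomial of degree $n$ is a section of a line bundle on $\PP^1$, and one can equally well obtain fields from the zeros of sections on any other fixed curve; see~\cite{Charles,LOT}. Here we let the curve vary with $n$, so that its genus is a small fixed multiple of $n$. We take it from an unramified tower of the kind constructed recently by Keller and Pagano~\cite{KP} and by Chenal~\cite{Chenal}.

The integral sections form a lattice of rank close to $n$. A norm argument bounds its minimum distance from below, and Bost's inequality for the Faltings height bounds its determinant from above. This gives many short sections, but says nothing about the Galois action on their zeros. To control this action we need short sections in prescribed residue classes, that is, a bound on the {\it covering radius}. It has to be of exactly the right order, since any unbounded loss would be raised to the power $n$ in the discriminant. We obtain such a bound by combining the multiplication of sections with the action of the covering group.

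\subsection{Outline of the main results}

In Section~\ref{sec:cover} we prove the bound on the covering radius, and in Section~\ref{sec:disc} we estimate the discriminant of the field defined by a short section. We then show in Theorem~\ref{thm:main} that for each $\eps>0$ there is a constant $c(\eps)$ such that
$$
N_n(X)\ge X^{1/2-\eps}\qquad\mbox{for all } n\ge2 \mbox{ and all } X\ge c(\eps)^n.
$$
By Theorem~\ref{thm:signature}, for large $n$ one can also prescribe the proportion of real embeddings to within $\eps$. For fixed $n$ our estimate is weaker than~\eqref{eq:BSW}; what it adds is the range.

In particular, in every degree, prime or not, there are exponentially many $S_n$-fields of bounded root discriminant. In Section~\ref{sec:compare} we deduce that $b_nX$ does not give the size of $N_n(X)$ anywhere in the range $c^n\le X\le n^{(1-\delta)n}$ when $n$ is large. We end with some questions.

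\section{Preliminaries}

\subsection{Some facts about lattices}

For a Euclidean lattice $\Lambda$, we write $\det\Lambda$ for its covolume in $\Lambda\otimes\R$ (with $\det\{0\}=1$) and $\rho(\Lambda)$ for its covering radius. A {\it quotient\/} of $\Lambda$ is a lattice $\Lambda/\Lambda'$, where $\Lambda'$ is a primitive sublattice, with the norm given by orthogonal projection. Its determinant is $\det\Lambda/\det\Lambda'$.

\begin{lemma}\label{lem:reverse}
Let $\Lambda$ have rank $d$, and suppose that $\det Q\le T^{\rk Q}$ for every quotient $Q$ of $\Lambda$. Then $\rho(\Lambda)\ll T\sqrt d$, where the implied constant is absolute.
\end{lemma}

\begin{proof}
A lattice is {\it stable\/} if it has determinant $1$ and all its sublattices have determinant at least $1$. Regev and Stephens-Davidowitz~\cite[Section~6]{RS} have shown that a stable lattice of rank $d$ has covering radius $O(L_d\sqrt d)$, where $L_d$ is the largest isotropic constant of a symmetric convex body of dimension at most $d$. By the theorem of Klartag and Lehec~\cite{KL}, we have $L_d=O(1)$.

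The successive quotients $Q_i$ of the canonical filtration of $\Lambda$ are dilates of stable lattices, and the numbers $(\det Q_i)^{1/\rk Q_i}$ increase with $i$; see~\cite[Section~2]{RS}. The last of them is at most $T$. Hence, $\rho(\Lambda)^2\le\sum_i\rho(Q_i)^2\ll T^2d$.
\end{proof}

\begin{lemma}\label{lem:schur}
Let $M\subseteq\Z^m$ be a subgroup of finite index $I$, which is invariant under a transitive group of permutations of the coordinates. Then the group generated by the coordinatewise products of two elements of $M$ contains $N\Z^m$ for some positive integer $N\le I^{6/m}$.
\end{lemma}

\begin{proof}
Fix a prime $p$, put $a_p=\lfloor 3v_p(I)/m\rfloor$, and let
$$
M'=\{v\in\Z_p^m\ :\ p^{a_p}v\in M\otimes\Z_p\}.
$$
The dimension $r$ of $(\Z_p^m/M')\otimes\F_p$ is the number of elementary divisors of $M$ divisible by $p^{a_p+1}$. So, $r(a_p+1)\le v_p(I)$, which gives $r<m/3$.

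Consider the matroid on $\{1,\ldots,m\}$ defined by the images of the unit vectors in this space. Averaging over the translates of one basis, we see that every subset $J$ has rank $r(J)\ge r|J|/m$. Therefore,
$$
3(r-r(J))\le 3r(m-|J|)/m\le m-|J|.
$$
By Edmonds' theorem~\cite{Edm}, these inequalities imply that there are three disjoint bases. By Nakayama's lemma, each of them generates $\Z_p^m/M'$.

Given $i$, two of the three bases, say $J$ and $J'$, do not contain $i$. Then $M'$ contains two vectors with $i$-th coordinate $1$, supported on $J\cup\{i\}$ and $J'\cup\{i\}$, respectively. Their product is the $i$-th unit vector. Thus, we can take $N=\prod_pp^{2a_p}$.
\end{proof}

\subsection{Two counting lemmas}

Both statements below are of a standard type, but we need their dependence on the genus and on the degree.

\begin{lemma}\label{lem:prime}
Let $Y$ be a smooth projective geometrically connected curve of genus $\gamma\ge2$ over $\F_p$, $p\ge3$, with a rational point. Then every divisor class of degree $j\ge8\gamma$ contains a closed point.
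\end{lemma}

\begin{proof}
Let $h\le(1+\sqrt p)^{2\gamma}\le p^{2\gamma}$ be the class number. Let $\Psi$ be the sum of $\deg Q$ over the closed points $Q$ which have a positive multiple in the given class. The orthogonality of the characters of the class group and the Riemann hypothesis for their $L$-functions~\cite[Chapter~9]{Rosen} give
$$
\Psi\ge p^j/h-2\gamma p^{j/2}\ge(9^\gamma-2\gamma)p^{j/2}.
$$
The points of degree less than $j$ contribute at most
$$
\sum_{i\le j/2}\#Y(\F_{p^i})\le(4\gamma+4)p^{j/2},
$$
which is smaller.
\end{proof}

For $\theta\in\K$, let $H_\K(\theta)=\prod_v\max\{1,|\theta|_v\}$ be the height relative to $\K$, the absolute values being normalised as in the product formula. If $\K=\Q(\theta)$, this is the Mahler measure of the minimal polynomial of $\theta$ over $\Z$. The next bound is a weak form of a result of Schmidt~\cite{Schmidt}.

\begin{lemma}\label{lem:height}
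For $T\ge1$, a number field $\K$ of degree $n$ has at most $8^nT^2$ elements with $H_\K(\theta)\le T$.
\end{lemma}

\begin{proof}
Choose a prime $\ell$ with $2T^{2/n}<\ell\le4T^{2/n}$. For two distinct such elements we have
$$
\prod_v\frac{|\theta-\theta'|_v}{\max\{1,|\theta|_v\}\max\{1,|\theta'|_v\}}\ge T^{-2}.
$$
If they had the same image in $\PP^1(\Z_\K/\ell\Z_\K)$, where $\Z_\K$ is the ring of integers, the product would be at most $2^n\ell^{-n}<T^{-2}$. It remains to note that this projective line has at most $(2\ell)^n$ points.
\end{proof}

\subsection{A tower of curves}

By a {\it Gauss valuation\/} of a finite extension of $\Q(x)$ we mean a valuation above the one defined by the prime ideal $p\Z[x]$, for some prime $p$.

The next lemma is a version of the results of Keller and Pagano~\cite{KP} and Chenal~\cite{Chenal}, to whom the use of the Golod--Shafarevich inequality on arithmetic surfaces is due. As in~\cite{Chenal}, we specialise at the prime $2$. We give a full proof, because we need the statement in this particular form.

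\begin{lemma}\label{lem:tower}
There are a hyperelliptic curve $C\colon y^2=q(x)$ of genus $g\ge2$, where $q\in\Z[x]$ has degree $2g+1$, and an even positive integer $\Delta$ with the following property. For every power $m$ of $2$ there is a geometrically connected \'etale Galois cover $\pi\colon Y\to C$ over $\Q$, with group $G$ of order $m$, such that:
\begin{enumerate}
\item[(i)] the point $P$ at infinity of $C$ has $m$ rational preimages $P_1,\ldots,P_m$;
\item[(ii)] the normalisation $\cY$ of the $x$-line $\PP^1_\Z$ in $\Q(Y)$ is smooth over $\Z[1/\Delta]$, its fibres there are geometrically connected, and $G$ acts freely on them;
\item[(iii)] at every Gauss valuation, the different of $\Q(Y)/\Q(x)$ divides $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be large, let $b$ be the power of $2$ with $4g\le b<8g$, and let $C$ be the curve
$$
z^2=f_0\cdots f_g,\qquad f_i=(t-i)(t-i-b).
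$$
It takes the required form for $x=1/t$ and $y=zx^{g+1}$. Let $S$ be the set of primes up to $9g$. Put $u_i=b/(4(t-i))$, so that $f_i=(t-i)^2(1-4u_i)$. Let $\cC$ be the normalisation in $\Q(C)$ of the closure of the image of $(x,u_0,\ldots,u_g)$ in $(\PP^1_\Z)^{g+2}$. Away from $2$ it is the normalisation of the $x$-line, and so it is smooth outside $S$.

We claim that adjoining $\sqrt{f_0},\ldots,\sqrt{f_g}$ gives a cover of $\cC$ which is \'etale over every point $\xi$ of the fibre at $2$. If $u_i$ is regular at $\xi$, then adjoining $\sqrt{f_i}$ amounts to solving the \'etale equation $w^2+w+u_i=0$. Suppose that some $u_i$ is not regular at $\xi$, so that $u_i^{-1}$ is regular and vanishes there. For $j\ne i$ the number $\beta=b/(4(i-j))$ is a $2$-adic integer, and hence
$$
u_j=\beta/(1+\beta u_i^{-1})
$$
is regular at $\xi$. As $f_0\cdots f_g$ is a square, the cover is generated by the $\sqrt{f_j}$ with $j\ne i$, and the claim follows. This cover has geometric degree $2^g$.

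Let $\Pi$ be the maximal pro-$2$ quotient of $\pi_1(C_{\Qbar},P)$, with topological generators $\gamma_1,\ldots,\gamma_{2g}$. The rational point $P$ gives a splitting
\begin{equation}\label{eq:split}
\pi_1(C,P)=\pi_1(C_{\Qbar},P)\rtimes\Gal(\Qbar/\Q).
\end{equation}
For a prime $p$, let $R_p\subset\Qbar$ be a strict henselisation of $\Z_{(p)}$, let $I_p$ be the corresponding inertia group, and let $\Pi_p$ be the maximal pro-$2$ quotient of $\pi_1(\cC\otimes R_p,P)$. The map $\pi_1(C_{\Qbar},P)\rtimes I_p\to\Pi_p$ is onto, since $\cC$ is normal. It is trivial on $I_p$, since $P$ extends to a section. So, we have surjections $\Pi\to\Pi_p$.

For $p\notin S$ these are isomorphisms by~\cite[Expos\'e~X]{SGA1}, and thus $I_p$ acts trivially on $\Pi$. All Weierstrass points of $C$ are rational, so $\Gal(\Qbar/\Q)$ acts trivially on the Frattini quotient of $\Pi$. It therefore acts on $\Pi$ through a pro-$2$ group unramified at the primes outside $S$. Counting quadratic fields, we see that this group has $|S|+1$ topological generators $\sigma_j$.

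For $p=2$, the group $H^2(\Pi_2,\F_2)$ embeds in $H^2_{\text{\'et}}(\cC\otimes R_2,\F_2)$. The latter vanishes by proper base change and the Artin--Schreier sequence on the closed fibre. Hence, $\Pi_2$ is a free pro-$2$ group, and by the claim its rank is at least $g$.

Let $\Gamma$ be the quotient of $\Pi_2$ by the closed normal subgroup generated by the images of the elements $\sigma_j(\gamma_i)\gamma_i^{-1}$. They lie in the Frattini subgroup, and there are $2g(|S|+1)$ of them. We fix $g$ so large that this number is less than $g^2/4$. A finite $2$-group with a minimal set of $d\ge1$ generators needs more than $d^2/4$ relations~\cite[Theorem~3.9.7]{NSW}. So, $\Gamma$ is infinite and has a quotient $G$ of order $m$.

The map $\Pi\to G$ is Galois invariant. Therefore, it extends to the group~\eqref{eq:split}, trivially on the second factor. This defines a cover $Y$ which satisfies~(i). For $p=2$ and for $p\notin S$, its restriction to $\pi_1(C_{\Qbar},P)\rtimes I_p$ factors through $\Pi_p$. Thus, the normalisation of $\cC$ in $\Q(Y)$ is \'etale over $\cC$ above these primes. With Zariski's connectedness theorem this gives~(ii), provided that all primes in $S$ divide $\Delta$.

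Finally, above $p\notin S$ the different in~(iii) is trivial. Above an odd $p\in S$ it divides $p$, because $\Q(Y)/\Q(x)$ is a tower of quadratic extensions and so is tame. The Gauss valuations of $\Q(C)$ correspond to prime divisors of $\cC$, so above $2$ the different is that of $\Q(C)/\Q(x)$. It remains to choose $\Delta$ accordingly.
\end{proof}

\subsection{Lattices from the tower}\label{sec:lattices}

We fix $C$ once and for all, and we let $Y$ be as in Lemma~\ref{lem:tower}. Put $H=P_1+\ldots+P_m$. Then $x$ has polar divisor $2H$, the divisor of $dx/y$ is $(2g-2)H$, and $Y$ has genus $(g-1)m+1$.

Let $B$ be the integral closure of $\Z[x]$ in $\Q(Y)$. It consists of the functions which have no poles outside $H$ and are integral at all Gauss valuations. We denote Riemann--Roch spaces by $L(\cdot)$. For an effective divisor $A$ supported on $H$, we set
$$
\Lambda(A)=B\cap L(A)\mand\Lambda_k=\Lambda(kH).
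$$
Since $B$ is finite over $\Z[x]$, the group $\Lambda(A)$ is a lattice of full rank in $L(A)$. If $f\in\Lambda_{2j}$, the $i$-th coefficient of the characteristic polynomial of $f$ over $\Q(x)$ lies in $\Z[x]$ and has degree at most $ij$. Hence,
\begin{equation}\label{eq:integral}
f/x^j\mbox{ is integral over }\Z[1/x]\qquad(f\in\Lambda_{2j}).
\end{equation}

Fix a smooth metric on $\cO_C(P)$, invariant under complex conjugation, whose Chern form $\nu$ is positive. Let $\varphi$ be the length of the section $1$, so that $\varphi^{-2}\asymp\max\{1,|x|\}$. We pull these back to $Y(\C)$, which then has volume $m$. For $f\in L(kH)\otimes\C$, put
$$
|f|_k=|f|\varphi^k,\qquad\|f\|_k^2=\int_{Y(\C)}|f|_k^2\,\nu,\qquad\|f\|_{k,\infty}=\max_{Y(\C)}|f|_k.
$$
We regard $\Lambda_k$ and its sublattices as Euclidean lattices for $\|\cdot\|_k$. The group $G$ acts on $\Lambda_k$ and preserves both norms.

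{\it From now on, implied constants may depend on $k$, but never on $m$.}

Let $U\subset C(\C)$ be a closed disc in a coordinate chart. Its preimage is a disjoint union of $m$ copies $U'$ of $U$, which we call {\it sheets}. The mean value inequality on a slightly larger disc gives
\begin{equation}\label{eq:sheets}
\sum_{U'}\max_{U'}|f|_k^2\ll_U\|f\|_k^2.
\end{equation}
Covering $C(\C)$ by finitely many discs, we obtain, uniformly in $z\in C(\C)$,
\begin{equation}\label{eq:fibre}
\sum_{\pi(Q)=z}|f|_k(Q)^2\ll\|f\|_k^2.
\end{equation}
Let $\Nm$ be the norm from $\Q(Y)$ to $\Q(x)$, an extension of degree $2m$. By~\eqref{eq:fibre} and the inequality of arithmetic and geometric means,
\begin{equation}\label{eq:norm}
\max_{|x|=1}|\Nm f|^{1/m}\ll\|f\|_k^2/m\qquad(f\in\Lambda_k).
\end{equation}

\begin{lemma}\label{lem:min}
Every non-zero $f\in\Lambda_k$ satisfies $\|f\|_k\gg\sqrt m$ and $\|f\|_{k,\infty}\gg1$. Every sublattice of $\Lambda_k$ has determinant at least $e^{-O(m)}$.
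\end{lemma}

\begin{proof}
As $\Nm f$ is a non-zero integer polynomial, the left hand side of~\eqref{eq:norm} is at least $1$. This gives the first bound, and hence the second. The third follows from Minkowski's theorem, because $\rk\Lambda_k\ll m$.
\end{proof}

For the opposite inequality we use a theorem of Bost~\cite{Bost}, a proof of which is given in~\cite[Appendix]{GR}: the stable Faltings height of an abelian variety of dimension $d$ is at least $-c_0d$, where $c_0$ is an absolute constant. The Faltings height over the ground field is at least the stable one, and so obeys the same bound.

\begin{lemma}\label{lem:det}
For even $k\ge2g$, we have $\det\Lambda_k\le e^{O(m)}$.
\end{lemma}

\begin{proof}
Write $k=2g-2+2j$, and fix a monic squarefree $r\in\Z[x]$ of degree $2j$, coprime to $q$. Let $Y'$ be the ramified double cover $w^2=r(x)$ of $Y$. It has rational points above $P_1$. Its regular differentials are
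$$
\omega=(f+wf')\frac{dx}{yw},\qquad f\in L(kH),\quad f'\in L((2g-2)H).
$$
The two summands are orthogonal, since they have opposite signs under $w\mapsto-w$. From $|dx/y|^2\asymp\varphi^{4g-4}\nu$ and $|r|\ll\varphi^{-4j}$ we get
\begin{equation}\label{eq:compare}
\|f\|_k^2+\|f'\|_{2g-2}^2\ll\Bigl|\int_{Y'(\C)}\omega\wedge\overline\omega\Bigr|.
\end{equation}

Let $\cY'$ be a desingularisation of the normalisation of $\PP^1_\Z$ in $\Q(Y')$, and let $\Omega$ be the lattice of global sections of its dualising sheaf. As $\cY'$ is regular and has a section, $\mathrm{Pic}^0_{\cY'/\Z}$ is the identity component of the N\'eron model of the Jacobian $J$ of $Y'$; see~\cite[Section~9.5, Theorem~4]{BLR}. By duality, $\Omega$ is the lattice of N\'eron differentials of $J$. So, for the norm on the right of~\eqref{eq:compare}, $-\log\det\Omega$ is the Faltings height of $J$ over $\Q$, up to a normalising term $O(\dim J)$. Since $\dim J\ll m$, Bost's theorem yields $\det\Omega\le e^{O(m)}$.

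If $\omega\in\Omega$, then at each Gauss valuation $\omega/dx$ lies in the inverse different of $\Q(Y')/\Q(x)$. There $w$ is a unit and $y$ is integral, and by Lemma~\ref{lem:tower}(iii) the different divides $2\Delta$. Hence, $2\Delta(f\pm wf')$ are integral, which gives $4\Delta f\in\Lambda_k$ and $4\Delta f'\in\Lambda_{2g-2}$. Thus, $4\Delta\Omega$ embeds with finite index in $\Lambda_k\oplus\Lambda_{2g-2}$, and~\eqref{eq:compare} shows that
$$
\det\Lambda_k\cdot\det\Lambda_{2g-2}\le e^{O(m)}.
$$
We conclude by applying Lemma~\ref{lem:min} to the second factor.
\end{proof}

\begin{lemma}\label{lem:sup}
There is a constant $T_1$, independent of $m$, such that the elements $f\in\Lambda_{2g}$ with $\|f\|_{2g,\infty}\le T_1$ span a subspace of codimension at most $m/5$ in $L(2gH)$.
\end{lemma}

\begin{proof}
Put $k=2g$ and $d=\rk\Lambda_k$. By Cauchy's estimate on the sheets, $|f|_k$ has Lipschitz constant $O(\|f\|_{k,\infty})$. So, there is a finite set $\Sigma\subset C(\C)$, independent of $m$, for which
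$$
\|f\|_{k,\infty}\le2\max_{\pi^{-1}(\Sigma)}|f|_k.
$$
Let $T\ge1$. By Lemma~\ref{lem:det} and van der Corput's form of Minkowski's theorem, at least $T^de^{-O(m)}$ elements of $\Lambda_k$ satisfy $\|f\|_k\le T\sqrt m$. By~\eqref{eq:fibre}, their values on $\pi^{-1}(\Sigma)$, taken in unit frames, lie in a ball of radius $O(T\sqrt m)$ in $\R^{2|\Sigma|m}$. This ball is covered by $e^{O(m)}$ cubes of side $T$. Taking differences within one cube, we find $T^de^{-O(m)}$ elements with $\|f\|_{k,\infty}\le3T$.

On the other hand, if such elements span a space of dimension $d'$, then by Lemma~\ref{lem:min} and a packing argument there are at most $T^{d'}e^{O(m)}$ of them. Therefore, $T^{d-d'}\le e^{O(m)}$, and it suffices to take $T$ large.
\end{proof}

\subsection{Products and interpolation}

The first half of the next proof is the usual description of multiplication forms of low rank by secant divisors; compare with~\cite{EKS}. The group action then shows that these divisors are empty.

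\begin{lemma}\label{lem:VW}
Let $V\subseteq L(2gH)$ and $W\subseteq L(4gH)$ be $G$-invariant subspaces, each of codimension at most $m/5$. Then the products of elements of $V$ with elements of $W$ span $L(6gH)$.
\end{lemma}

\begin{proof}
We work over $\Qbar$. Let $\Phi$ be the space of linear forms on $L(6gH)$ which vanish on all these products. We say that a form is {\it carried\/} by an effective divisor $Z$ if it vanishes on $L(6gH-Z)$. By the Riemann--Roch theorem, if $\deg Z+\deg Z'\le2m$, then
$$
L(6gH-Z)+L(6gH-Z')=L(6gH-\min\{Z,Z'\}).
$$
So, a form carried by two such divisors is carried by their minimum.

Let $\phi\in\Phi$. The pairing $\phi(ff')$ on $L(2gH)\times L(4gH)$ vanishes on $V\times W$, so its rank $r$ is at most $2m/5$. Let $U\subseteq L(2gH)$ be its left kernel, which has codimension $r$, and let $Z$ be the base divisor of $U$. Every effective divisor of degree $r+1\le m$ imposes independent conditions on $L(2gH)$, so $\deg Z\le r$. Two general elements of $U$ give an exact sequence
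$$
0\to\cO(2gH+Z)\to\cO(4gH)^2\to\cO(6gH-Z)\to0,
$$
whose first term has no $H^1$. Hence, $\phi$ is carried by $Z$. It follows that there is a least divisor $Z(\phi)$ of degree less than $m/2$ which carries $\phi$.

Now choose $\phi\in\Phi$ with $\deg Z(\phi)$ maximal. Let $\psi\in\Phi$, and put $Z=\max\{Z(\phi),Z(\psi)\}$. No proper subdivisor of $Z$ carries both $\phi$ and $\psi$. So, for all but finitely many $\lambda$, the form $\phi+\lambda\psi$ is carried by $Z$ and by no proper subdivisor. This forces $Z\le Z(\phi+\lambda\psi)$, and by maximality $Z(\psi)\le Z(\phi)$.

Taking for $\psi$ the translates of $\phi$, we see that $Z(\phi)$ is $G$-invariant. Since $G$ acts freely and $\deg Z(\phi)<m$, we get $Z(\phi)=0$. Thus, $\Phi=\{0\}$.
\end{proof}

For $k\ge2g$, let $e_k$ be the monomial $x^a$ or $x^ay$ which has a pole of order exactly $k$ at $P$. We define the {\it leading coefficients\/} of $f\in L(kH)$ by
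$$
\lambda_k(f)=\bigl((f/e_k)(P_1),\ldots,(f/e_k)(P_m)\bigr)\in\Q^m.
$$
The map $\lambda_k$ is onto, and its kernel is $L((k-1)H)$.

\begin{lemma}\label{lem:interp}
Let $k\ge6g$.
\begin{enumerate}
\item[(i)] We have $\lambda_k(\Lambda_k)\supseteq N\Z^m$ for some positive integer $N\ll1$.
\item[(ii)] For every $v\in\R^m$ there is $f\in L(kH)\otimes\R$ with $\lambda_k(f)=v$ and $\|f\|_k\ll|v|$, where $|v|$ is the Euclidean length.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By~\eqref{eq:integral}, the group $M=\lambda_{2g}(\Lambda_{2g})$ lies in $\Z^m$. It is invariant under $G$, which permutes the $P_i$ transitively. By~\eqref{eq:fibre}, the operator norm of $\lambda_{2g}$ is $O(1)$. So, by Lemmas~\ref{lem:min} and~\ref{lem:det},
$$
[\Z^m:M]\le e^{O(m)}\det(\Lambda_{2g}/\Lambda_{2g-1})\le e^{O(m)}.
$$
Since $e_{4g}=e_{2g}^2$, Lemma~\ref{lem:schur} gives $\lambda_{4g}(\Lambda_{4g})\supseteq N\Z^m$ with $N\ll1$. It remains to multiply by $e_{k-4g}\in B$.

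(ii) Fix a smooth function on $C(\C)$ which is supported in a disc about $P$ and equals $1$ near $P$. Let $\chi_i$ be its lift to the sheet containing $P_i$, and put $f_0=e_k\sum_iv_i\chi_i$. The form $\overline\partial f_0$ vanishes near $H$. So, we may view it as a form with values in
$$
\cO((k-1)H)\cong\Omega^1_Y\otimes\cO((k-2g+1)H),
$$
and its $L^2$-norm is $O(|v|)$. The last factor has Chern form $(k-2g+1)\nu\ge\nu$, and all metrics are pulled back from $C$. By H\"ormander's $L^2$-estimate~\cite[Chapter~VIII]{Dem}, there is a smooth section $u$ of $\cO((k-1)H)$ with $\overline\partial u=\overline\partial f_0$ and $L^2$-norm $O(|v|)$. We take for $f$ the average of $f_0-u$ and its conjugate under the real structure of $L(kH)\otimes\C$.
\end{proof}

\section{Main results}

\subsection{The covering radius}\label{sec:cover}

In view of Lemma~\ref{lem:min}, the following bound is sharp up to the implied constant.

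\begin{theorem}\label{thm:cover}
Let $k>6g$, and let $A$ be a divisor with $(k-1)H\le A\le kH$. Then, for the norm $\|\cdot\|_k$, we have
$$
\rho(\Lambda(A))\ll\sqrt m.
$$
\end{theorem}

\begin{proof}
We first prove the same bound for $\Lambda_{6g}$, by an argument with slopes.

For $T_2>1$, choose a sublattice $M\subseteq\Lambda_{4g}$ which minimises $T_2^{-\rk M}\det M$. Every quotient $M'$ of $M$ then satisfies $\det M'\le T_2^{\rk M'}$. Besides, by Lemmas~\ref{lem:min} and~\ref{lem:det},
$$
T_2^{\rk\Lambda_{4g}-\rk M}\le\det\Lambda_{4g}/\det M\le e^{O(m)}.
$$
We fix $T_2$, independently of $m$, so large that $M$ has corank at most $m/5$. Let $W$ be the span of the lattices $\gamma M$, $\gamma\in G$, and let $V$ be the space from Lemma~\ref{lem:sup}. Both are $G$-invariant.

Let $Q$ be a non-zero quotient of $\Lambda_{6g}$ for which $T=(\det Q)^{1/\rk Q}$ is largest. Then every sublattice $Q'$ of $Q$ has $\det Q'\ge T^{\rk Q'}$. By Lemma~\ref{lem:VW}, there are $s\in\Lambda_{2g}$ with $\|s\|_{2g,\infty}\le T_1$ and $\gamma\in G$ such that the composite
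$$
\gamma M\stackrel{s}{\longrightarrow}\Lambda_{6g}\longrightarrow Q
$$
is non-zero. Its operator norm is at most $T_1$. So, its image $Q'$ satisfies $\det Q'\le(T_1T_2)^{\rk Q'}$, and hence $T\le T_1T_2$. Now Lemma~\ref{lem:reverse} gives $\rho(\Lambda_{6g})\ll\sqrt m$.

We continue by induction on $k$. Write $A=(k-1)H+E$, and note that $L(A)$ consists of those $f\in L(kH)$ for which $\lambda_k(f)$ is supported on $E$. Let $h\in L(A)\otimes\R$. By Lemma~\ref{lem:interp}(i), there is $f_1\in\Lambda(A)$ with $|\lambda_k(h-f_1)|\le N\sqrt m$. By Lemma~\ref{lem:interp}(ii), there is $f_2$ with $\|f_2\|_k\ll\sqrt m$ and
$$
h-f_1-f_2\in L((k-1)H)\otimes\R.
$$
By the bound for $\Lambda_{k-1}$, and since $\|\cdot\|_k\ll\|\cdot\|_{k-1}$, this vector lies within $O(\sqrt m)$ of some $f_3\in\Lambda_{k-1}$. Thus, $\|h-f_1-f_3\|_k\ll\sqrt m$, as required.
\end{proof}

\subsection{Fields from short sections}\label{sec:disc}

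We now bound the discriminant by comparing the determinants of two lattices.

\begin{theorem}\label{thm:disc}
Let $0\le A\le kH$ be a divisor of degree $n\ge2$, let $R\ge1$, and let $f\in\Lambda(A)$ be non-zero with $\|f\|_k\le R\sqrt m$. Suppose that $Z=\dv f+A$ is a single closed point, and that its residue field $\K$ is generated by $\theta=x(Z)$. Then,
$$
H_\K(\theta)\le e^{O(m)}R^{2m}\mand|D_\K|\le e^{O(m)}R^{2(k+2g+1)m}.
$$
\end{theorem}

\begin{proof}
As $n\ge2$, the point $Z$ is not one of the $P_i$. So, the non-zero integer polynomial $\Nm f$ vanishes at $\theta$. Its Mahler measure is therefore at least $H_\K(\theta)$, and the first bound follows from~\eqref{eq:norm}.

Let $2j$ be the even one of $k+2g$ and $k+2g+1$. Since $\deg(2jH-Z)\ge2gm$, evaluation at $Z$ maps $L(2jH)$ onto $\K$. Let $\Lambda'\subset\Lambda_{2j}$ be the kernel, and let $h_1,\ldots,h_n\in\Lambda_{2j}$ lift a basis of $\Lambda_{2j}/\Lambda'$. Denote by $Z_1,\ldots,Z_n$ the complex points of $Z$, and put
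$$
\Theta=\bigl|\det\bigl(h_l(Z_i)\bigr)_{1\le i,l\le n}\bigr|.
$$

Let $\mathfrak a$ be the denominator ideal of $\theta$, and let $\mathrm N\mathfrak a$ be its norm. The $h_l$ are integral over $\Z[x]$ and satisfy~\eqref{eq:integral}. Hence, the $h_l(Z)$ span a subgroup of finite index in $\mathfrak a^{-j}$, and
$$
\Theta\ge|D_\K|^{1/2}(\mathrm N\mathfrak a)^{-j}.
$$
On the other hand, evaluation at $Z_i$ is a linear form which vanishes on $\Lambda'$. By~\eqref{eq:fibre}, its norm is $O(\max\{1,|x(Z_i)|\}^j)$. Since $n\ll m$, Hadamard's inequality yields
$$
\Theta\le e^{O(m)}\frac{\det\Lambda_{2j}}{\det\Lambda'}\prod_{i=1}^n\max\{1,|x(Z_i)|\}^j.
$$
The fraction is at most $e^{O(m)}$ by Lemmas~\ref{lem:min} and~\ref{lem:det}. Combining the two estimates, we obtain $|D_\K|\le e^{O(m)}H_\K(\theta)^{2j}$, which implies the second bound.
\end{proof}

\subsection{Counting the fields}\label{sec:count}

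We write $s(\K)$ for the number of real embeddings of $\K$.

\begin{theorem}\label{thm:signature}
For each $\eps>0$ there are $n_0(\eps)$ and $c(\eps)$ such that, for all $n\ge n_0(\eps)$, $X\ge c(\eps)^n$ and $\tau\in[0,1]$, there are at least $X^{1/2-\eps}$ non-isomorphic $S_n$-fields $\K$ with
$$
|D_\K|\le X\mand|s(\K)-\tau n|\le\eps n.
$$
\end{theorem}

\begin{proof}
Fix an integer $\kappa\ge24g$ such that $\eta=(2g+2)/\kappa\le\eps/2$. For large $n$, let $m$ be the power of $2$ with $\kappa m\le n<2\kappa m$. Put $k=\lfloor n/m\rfloor+1\le2\kappa$, and choose a divisor $A$ of degree $n$ with $(k-1)H\le A\le kH$. The lattice $\Lambda(A)$ has rank
$$
d=n-(g-1)m.
$$
In this proof all implied constants depend only on $\eps$.

We begin with the Galois group. Fix three distinct primes $p_1,p_2,p_3$ which do not divide $\Delta$. By Lemma~\ref{lem:tower}(ii), reduction modulo $p_i$ embeds $\Lambda(A)/p_i\Lambda(A)$ in the Riemann--Roch space of $A$ on the fibre of $\cY$. Both have dimension $d$, so they are equal.

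Choose a prime $\ell$ with $n/2<\ell<2n/3$. The genus of $Y$ is at most $gm\le n/24$. So, by Lemma~\ref{lem:prime}, on each of the three fibres every class of degree at least $n/3$ contains a closed point. Hence, there are sections whose divisors of zeros consist of closed points of degrees
$$
(n),\qquad(n-1,1)\mand(\ell,n-\ell),
$$
respectively, where the point of degree $1$ is the reduction of $P_1$. They define a coset $\mathcal F$ of $p_1p_2p_3\Lambda(A)$ in $\Lambda(A)$.

For $f\in\mathcal F$, the divisor $\dv f+A$ on $\cY\otimes\Z_{(p_i)}$ is finite and flat with reduced closed fibre, and so it is \'etale. The prime $p_1$ shows that $\dv f+A$ is a single closed point of $Y$. Let $\K_f$ be its residue field. The Galois group of the normal closure of $\K_f$ contains an $n$-cycle, an $(n-1)$-cycle and an $\ell$-cycle. It is doubly transitive, so it contains $A_n$ by Jordan's theorem, and one of the first two cycles is odd. Thus, $\K_f$ is an $S_n$-field. In particular, its only proper subfield is $\Q$. Since $x$ has degree $2m<n$ on $Y$, its value at the point is irrational and generates $\K_f$.

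Next, we deal with the real embeddings. The sheets over a small disc about $P$, invariant under conjugation, are themselves invariant, because the $P_i$ are rational. So, there is a real half-line, independent of $m$, over which all points of $Y$ are real. Put $j=\lfloor(k-1)/2\rfloor$, and choose $a\equiv j\pmod2$ with $0\le a\le j$ and $|a-\tau j|\le1$. For each pair $(j,a)$ we fix a squarefree $h\in\R[x]$ of degree $j$, coprime to $q$, which has $a$ roots on this half-line and $j-a$ non-real roots. Then $h\in L(A)\otimes\R$ and $\|h\|_k\ll\sqrt m$. On $Y$ it has $2jm$ simple zeros, of which exactly $2am$ are real.

Surround the zeros of $h$ on $C$ by small disjoint discs not containing $P$, each of which is either invariant under conjugation or disjoint from $C(\R)$. For a small constant $\beta>0$ and a large $R$, consider those $f\in\mathcal F$ for which
\begin{equation}\label{eq:ball}
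\|f-Rh\|_k\le\beta R\sqrt m.
\end{equation}
By~\eqref{eq:sheets}, the inequality $|f-Rh|<R|h|$ holds on the boundaries of all but $O(\beta^2m)$ of the sheets over these discs. We fix $\beta$ so that there are at most $m$ exceptions. By Rouch\'e's theorem, $f$ has exactly one zero on each of the other sheets, and it is real if and only if the zero of $h$ is. As $0\le n-2jm<2m$, we get $|s(\K_f)-2am|\le3m$, and so
$$
|s(\K_f)-\tau n|\le7m\le7n/\kappa\le\eps n.
$$

It remains to count. By Theorem~\ref{thm:cover}, every point of $L(A)\otimes\R$ lies within $O(\sqrt m)$ of $\mathcal F$. Comparing volumes, we see that at least $e^{-O(n)}R^d$ elements of $\mathcal F$ satisfy~\eqref{eq:ball}, once $R$ exceeds a constant. They have $\|f\|_k\ll R\sqrt m$. Since $(k+2g+1)m\le n+(2g+2)m\le(1+\eta)n$, Theorem~\ref{thm:disc} gives
$$
|D_{\K_f}|\le(c_1R^{2+2\eta})^n
$$
for some $c_1$ depending only on $\eps$.

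Fix a field $\K$. If $\K_f\cong\K$, then by Theorem~\ref{thm:disc} the value of $x$ gives an element $\theta\in\K$ with $H_\K(\theta)\le e^{O(n)}R^{2m}$. By Lemma~\ref{lem:height}, there are at most $e^{O(n)}R^{4m}$ such elements. Each of them leaves at most $2m$ choices for the closed point $\dv f+A$. This point determines $f$ up to a rational factor, for which there are $O(R)$ choices by Lemma~\ref{lem:min}. Therefore, the number of non-isomorphic fields $\K_f$ is at least
$$
e^{-O(n)}R^{d-4m-1}\ge e^{-O(n)}R^{n-(g+4)m}\ge e^{-O(n)}R^{(1-\eta)n}.
$$
Finally, define $R$ by $X=(c_1R^{2+2\eta})^n$. If $X\ge c(\eps)^n$ with $c(\eps)$ large enough, then $R$ is as large as we need, and the number of fields is at least
$$
e^{-O(n)}X^{(1-\eta)/(2+2\eta)}\ge e^{-O(n)}X^{1/2-\eps/2}\ge X^{1/2-\eps}.
$$
This completes the proof.
\end{proof}

We can now state our result for all degrees.

\begin{theorem}\label{thm:main}
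For each $\eps>0$ there is a constant $c(\eps)$ such that
$$
N_n(X)\ge X^{1/2-\eps}
$$
for every integer $n\ge2$ and every $X\ge c(\eps)^n$.
\end{theorem}

\begin{proof}
For $n\ge n_0(\eps)$ this is contained in Theorem~\ref{thm:signature}. For the finitely many other degrees it follows from~\eqref{eq:BSW}, after increasing $c(\eps)$.
\end{proof}

\subsection{Comparison with the conjectured main term}\label{sec:compare}

Taking $\eps=1/4$ in Theorem~\ref{thm:main} and $c=\max\{c(1/4),16\}$, we obtain:

\begin{cor}\label{cor:bounded}
There is an absolute constant $c$ such that for every $n\ge2$ there are at least $2^n$ non-isomorphic $S_n$-fields with $|D_\K|^{1/n}\le c$.
\end{cor}

Bhargava's conjecture concerns a fixed degree, and our results do not contradict it. They do restrict the range in which it can hold.

\begin{cor}\label{cor:Bh}
Let $c$ be as in Corollary~\ref{cor:bounded}, and let $0<\delta<1$. If $n$ is sufficiently large in terms of $\delta$, then
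$$
N_n(X)\ge n^{\delta n/4}\,b_nX\qquad\mbox{for all }\ c^n\le X\le n^{(1-\delta)n}.
$$
\end{cor}

\begin{proof}
Put $\eps=\delta/8$. If $X\le c(\eps)^n$, the claim follows from $N_n(X)\ge1$ and~\eqref{eq:bn}. Otherwise, Theorem~\ref{thm:main} and~\eqref{eq:bn} give
$$
\frac{N_n(X)}{b_nX}\ge n^{n/2}e^{-O(n)}X^{-1/2-\eps}\ge n^{3\delta n/8}e^{-O(n)},
$$
which is enough.
\end{proof}

\section{Concluding questions}

Theorem~\ref{thm:cover} controls a section only in mean square. This is why Theorem~\ref{thm:signature} fixes the signature only approximately.

\begin{quest}
Is the covering radius of $\Lambda(A)$ for the norm $\|\cdot\|_{k,\infty}$ bounded independently of $m$?
\end{quest}

We also do not know whether Corollary~\ref{cor:bounded} gives the true order of growth.

\begin{quest}
For fixed $T$, is it true that $N_n(T^n)\le e^{O(n)}$ as $n\to\infty$?
\end{quest}

Finally, by Corollary~\ref{cor:Bh}, the next question can have a positive answer only with $\alpha\ge1$.

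\begin{quest}
Is there a constant $\alpha$ such that $N_n(X)\asymp b_nX$ uniformly for all large $n$ and all $X\ge n^{\alpha n}$?
\end{quest}

\begin{thebibliography}{99}

\bibitem{Bh} M.~Bhargava, `Mass formulae for extensions of local fields, and conjectures on the density of number field discriminants', {\it Int. Math. Res. Not.} (2007), Art. rnm052.

\bibitem{BSW1} M.~Bhargava, A.~Shankar and X.~Wang, `Squarefree values of polynomial discriminants~I', {\it Invent. Math.} {\bf 228} (2022), 1037--1073.

\bibitem{BSW2} M.~Bhargava, A.~Shankar and X.~Wang, `Squarefree values of polynomial discriminants~II', {\it Forum Math. Pi} {\bf 13} (2025).

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, {\it N\'eron models}, Springer, Berlin, 1990.

\bibitem{Bost} J.-B.~Bost, `Arakelov geometry on abelian varieties', {\it Conference on Arithmetical Geometry}, Max-Planck-Institut f\"ur Mathematik, Bonn, 1996.

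\bibitem{Charles} F.~Charles, `Arithmetic ampleness and an arithmetic Bertini theorem', {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 54} (2021), 1541--1590.

\bibitem{Chenal} P.~Chenal, `A proper arithmetic surface with infinite \'etale fundamental group', {\it Preprint}, 2026, arXiv:2610.05972.

\bibitem{Dem} J.-P.~Demailly, {\it Complex analytic and differential geometry}, Institut Fourier, Grenoble, 2012.

\bibitem{Edm} J.~Edmonds, `Lehman's switching game and a theorem of Tutte and Nash-Williams', {\it J. Res. Nat. Bur. Standards} {\bf 69B} (1965), 73--77.

\bibitem{EKS} D.~Eisenbud, J.~Koh and M.~Stillman, `Determinantal equations for curves of high degree', {\it Amer. J. Math.} {\bf 110} (1988), 513--539.

\bibitem{EV} J.~S.~Ellenberg and A.~Venkatesh, `The number of extensions of a number field with fixed degree and bounded discriminant', {\it Ann. of Math.} {\bf 163} (2006), 723--741.

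\bibitem{GR} \'E.~Gaudron and G.~R\'emond, `Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies', {\it Comment. Math. Helv.} {\bf 89} (2014), 343--403.

\bibitem{GS} E.~S.~Golod and I.~R.~Shafarevich, `On the class field tower', {\it Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 28} (1964), 261--272.

\bibitem{SGA1} A.~Grothendieck, {\it Rev\^etements \'etales et groupe fondamental (SGA~1)}, Lecture Notes in Math. 224, Springer, Berlin, 1971.

\bibitem{HM} F.~Hajir and C.~Maire, `Tamely ramified towers and discriminant bounds for number fields', {\it Compositio Math.} {\bf 128} (2001), 35--53.

\bibitem{KP} T.~Keller and C.~Pagano, `Golod--Shafarevich for arithmetic surfaces', {\it Preprint}, 2026, arXiv:2610.06461.

\bibitem{KL} B.~Klartag and J.~Lehec, `Affirmative resolution of Bourgain's slicing problem using Guan's bound', {\it Geom. Funct. Anal.} {\bf 35} (2025).

\bibitem{LOT} R.~J.~Lemke Oliver and F.~Thorne, `Rank growth of elliptic curves in non-abelian extensions', {\it Int. Math. Res. Not.} (2021), 18411--18441.

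\bibitem{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, {\it Cohomology of number fields}, 2nd ed., Springer, Berlin, 2008.

\bibitem{Odl} A.~M.~Odlyzko, `Bounds for discriminants and related estimates for class numbers, regulators and zeros of zeta functions: a survey of recent results', {\it S\'em. Th\'eor. Nombres Bordeaux} {\bf 2} (1990), 119--141.

\bibitem{Osada} H.~Osada, `The Galois groups of the polynomials $X^n+aX^l+b$', {\it J. Number Theory} {\bf 25} (1987), 230--238.

\bibitem{RS} O.~Regev and N.~Stephens-Davidowitz, `A reverse Minkowski theorem', {\it Ann. of Math.} {\bf 199} (2024), 1--49.

\bibitem{Rosen} M.~Rosen, {\it Number theory in function fields}, Springer, New York, 2002.

\bibitem{Schmidt} W.~M.~Schmidt, `Northcott's theorem on heights~I. A general estimate', {\it Monatsh. Math.} {\bf 115} (1993), 169--181.

\end{thebibliography}

\end{document}
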